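\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\twr}{twr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\oct}{oct}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\boldsymbol\delta}

\title{A polynomial counting lemma and elementary bounds\\ for hypergraph regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The regularity method for $k$-uniform hypergraphs comes in two versions, one based on discrepancy (R\"odl et al.) and one based on counting octahedra (Gowers). Both have Ackermann-type bounds, and even the known proofs that the two underlying notions agree rely on regularity lemmas.

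We prove that, in every uniformity, the plain discrepancy notion supports a counting lemma with polynomial bounds and is polynomially equivalent to Gowers's notion. We then show that every $k$-graph has a cylinder-type partition into regular complexes whose order is a tower of \emph{fixed} height $k-1$. For $k=3$ this double-exponential bound is best possible. As applications, we obtain the quasirandom subset lemma and R\"odl's theorem for $k$-graphs, with towers of height $2k-2$.

These results answer two questions of Gishboliner, Shapira and Wigderson, who proved tower-type bounds for $k=3$. We also show that the more rigid partitions they used require tower-type bounds.
\end{abstract}

\section{Introduction}
\subsection{Background}
\subsubsection{Two notions of hypergraph regularity}
A bipartite graph is regular if its edges are evenly spread over all pairs of large vertex sets. Up to a polynomial change in the error, this is the same as having the expected number of $4$-cycles, and it determines the counts of all small subgraphs \cite{CGW}.

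For hypergraphs the situation is less satisfactory. The regularity lemma cuts a $3$-graph into pieces $H$, each living on the triangles of a tripartite graph $G$. The obvious definition calls $H$ \emph{$\eps$-regular} if every subgraph of $G$ supports the expected number of edges of $H$, up to $\eps$ times the number of triangles of $G$. If $G$ has density $\delta$, the lemma can make $G$ as quasirandom as we like in terms of $\delta$, but it cannot prevent $\delta$ from being far smaller than $\eps$. So any argument that loses a power of $\delta$ is useless. In particular, the dense counting lemma of Kohayakawa, R\"odl and Skokan \cite{KRS} does not apply.

Both original approaches therefore strengthen the definition. Frankl and R\"odl \cite{FR}, and for general $k$ R\"odl and Skokan \cite{RS} and Nagle, R\"odl and Schacht \cite{NRS06}, test $H$ against the triangles of $r$ subgraphs at once, with $r$ large in terms of $\delta$. Gowers \cite{G06,G07} requires a small signed count of octahedra, and obtains a counting lemma with polynomial bounds. For $3$-graphs, it was later shown that $r=1$ already implies Gowers's condition \cite{NPRS,NRS24}, but these proofs use regularity lemmas and give very poor bounds. This led Gishboliner, Shapira and Wigderson to the following problem.

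\begin{question}[{\cite[Question 6.7]{GSW}}]\label{q:count}
Do notions of hypergraph regularity other than Gowers's admit a counting lemma with polynomial bounds?
\end{question}

\subsubsection{Cylinder regularity}
Moshkovitz and Shapira \cite{MS} proved that Ackermann-type bounds are unavoidable in the $k$-graph regularity lemma. For graphs, many applications avoid Szemer\'edi's lemma by using the cylinder regularity lemma of Duke, Lefmann and R\"odl \cite{DLR}. It partitions the $t$-tuples of vertices, rather than the vertices, and has exponential bounds. For example, Conlon and Fox \cite{CF} used it to find a large quasirandom subset in every graph. This in turn implies R\"odl's theorem \cite{R86} that a graph with a forbidden induced subgraph has a linear-sized set of density close to $0$ or $1$.

In their work on VC$_2$ dimension, Gishboliner, Shapira and Wigderson \cite{GSW} proved a cylinder regularity lemma for $3$-graphs with tower-type bounds, and conjectured that such bounds are necessary for it. They deduced $3$-graph versions of the two applications above, with bounds $\twr(2^{2^{\poly(1/\eps)}})$. Here $\twr(x)$ is a tower of twos of height $x$.

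\begin{question}[{\cite[Question 6.4]{GSW}}]\label{q:height}
Does either application hold with a tower of constant height?
\end{question}

\subsection{Hypergraph regularity with elementary bounds}
We answer both questions positively, in every uniformity. For $k$-graphs, the graph $G$ above is replaced by a \emph{$(k-1)$-complex}: a stack of $j$-graphs for $j<k$, each living on the cliques of the previous one.

\begin{theorem}[Informal statement; see Theorem \ref{thm:count}]\label{thm:count-inf}
Let $H$ be $\eps$-regular on a $(k-1)$-complex whose $j$th layer has relative density at least $\delta_j$ and is $\poly(\delta_j)$-regular, where $\delta_2\le\dots\le\delta_{k-1}\le\eps$. Then every fixed $k$-graph has the expected relative density in $H$, up to an error $O(\eps^c)$, where $c>0$ depends only on $k$. Moreover, $H$ is $O(\eps^c)$-quasirandom in the sense of Gowers.
\end{theorem}

Regularity is meant here in the weakest sense, $r=1$, so the theorem applies to the notions of \cite{FR,RS} for every $r$. Its proof uses no regularity lemma. The main step, Theorem \ref{thm:main}, does not involve the densities at all, so it also applies to sparse pseudorandom complexes.

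Theorem \ref{thm:count-inf} lets us combine the cheap refinement steps of the discrepancy notion with the counting power of Gowers's notion. Write $\exp_0(x)=x$ and $\exp_{j+1}(x)=2^{\exp_j(x)}$.

\begin{theorem}[Informal statement; see Theorem \ref{thm:cyl}]\label{thm:cyl-inf}
For every $t$-partite $k$-graph $H$, the crossing $t$-tuples can be partitioned into the clique sets of at most $\exp_{k-1}(\poly(t/\eps))$ complexes, so that all but an $\eps$-fraction of the tuples lie in a regular complex on which $H$ is $\eps$-regular.
\end{theorem}

\begin{theorem}[Informal statement; see Theorem \ref{thm:subset}]\label{thm:subset-inf}
Every large $k$-graph $H$ on $n$ vertices is $\eps$-regular on some regular complex with at least $n/\exp_{2k-2}(\poly(1/\eps))$ vertices. If $H$ omits a fixed induced subgraph, its relative density there can be taken to be at most $\eps$ or at least $1-\eps$.
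\end{theorem}

Thus a tower of height four suffices in Question \ref{q:height}. We also prove two lower bounds for $k=3$. First, the double-exponential bound in Theorem \ref{thm:cyl-inf} is best possible (Proposition \ref{prop:double}). Second, the partitions of \cite{GSW} are more rigid than ours, since within a vertex cylinder all chains come from the same three edge partitions. We show that this forces a tower-type number of edge parts (Proposition \ref{prop:tower}). This confirms \cite[Conjecture 6.5]{GSW}, with parts counted as chains, in the range of parameters used to prove the main theorem there.

\subsection{Outline of the proofs}
\subsubsection{Difficulties with extending the dense argument}
Let $f$ be the balanced indicator function of a $3$-graph, and suppose that its product over the faces of the octahedron on $x,x',y,y',z,z'$ has a large average. If $G$ is complete, we fix $x',y',z'$, and find that $f(x,y,z)$ correlates with a product of functions of pairs. If $G$ has density $\delta$, this correlation holds only inside neighborhoods of $x',y',z'$, which contain a $\delta^6$-fraction of the triangles. The local correlations need not be compatible with each other, and the task is to produce a global one.

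\subsubsection{Proof sketch of Theorem \ref{thm:count-inf}}
Let $W=\{x',y',z'\}$. We remove the adjacency constraints between $W$ and $x$, then $y$, then $z$. To detach $x$, we apply Cauchy--Schwarz in $y$ and $z$. Afterwards no test function involves both $x$ and $W$, so the constraints between them can be dropped by quasirandomness. We must then undo the Cauchy--Schwarz steps, which means turning a large octahedral average back into a correlation. This is the original problem with one variable fewer, so induction applies. Once $x,y,z$ are all detached, the best test functions no longer depend on $W$.

Trading a sparse constraint for new bounded functions is the \emph{densification} idea of Conlon, Fox and Zhao \cite{CFZ1,CFZ2}. In their setting only the top layer is sparse, and the new functions are explicit truncated averages. The new point here is to obtain these functions recursively, which allows every layer to be sparse.

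\subsubsection{Proof sketch of Theorem \ref{thm:cyl-inf}}
When Gowers's condition fails, his refinement lemma splits a graph into $3^{\delta^{-4}}$ parts, and iterating this gives a tower. A failure of $\eps$-regularity is witnessed by just $k$ sets, so we can split a complex into $2^k$ pieces, and treat each piece separately from then on. Splits at different levels interfere with each other, and we control this with entropy potentials, in the spirit of \cite{Tao,Fox}. Each layer then costs one exponential.

\paragraph{Organization}
Section \ref{sec:defs} contains the definitions and formal statements. The three theorems are proved in Sections \ref{sec:count}, \ref{sec:cyl} and \ref{sec:subset}, and the lower bounds in Section \ref{sec:lower}. Section \ref{sec:concl} lists open problems.

\section{Formal definitions and statements}\label{sec:defs}
\subsection{Complexes and patterns}
Fix $t\ge k\ge2$. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $k$ and may change from line to line. Given finite sets $X_1,\dots,X_t$ and $S\subseteq[t]$, let $X_S=\prod_{i\in S}X_i$, and let $x_S$ be the restriction of a tuple $x$ to $S$. A \emph{$t$-partite $k$-graph} $H$ consists of sets $H_S\subseteq X_S$ for $|S|=k$.

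\begin{definition}
A \emph{$(k-1)$-complex} $G$ consists of sets $G_S\subseteq K_S(G)$ for $1\le|S|\le k-1$, where
\[
K_S(G)=\{x\in X_S: x_T\in G_T\text{ for all }\emptyset\ne T\subsetneq S\}.
\]
Its \emph{cell} is $K(G)=\{x\in X_{[t]}:x_S\in G_S\text{ whenever }1\le|S|\le k-1\}$. We write $Y_i=G_{\{i\}}$. When a $k$-graph $H$ is given, we also put $G_S=H_S\cap K_S(G)$ for $|S|=k$. The \emph{relative densities} are $d_S=|G_S|/|K_S(G)|$, with $0/0=0$.
\end{definition}

\begin{definition}\label{def:reg}
For $2\le|S|\le k$, a \emph{test set} for $S$ is a set
\[
Q=\{x\in K_S(G):x_{S\setminus\{i\}}\in Q_i\text{ for all }i\in S\},\qquad\text{where }Q_i\subseteq G_{S\setminus\{i\}}.
\]
We call $G_S$ \emph{$\eps$-regular} if $\big||G_S\cap Q|-d_S|Q|\big|\le\eps|K_S(G)|$ for every test set $Q$. We say that $H$ is \emph{$\eps$-regular on $G$} if this holds whenever $|S|=k$.

Let $\bd=(\delta_1,\dots,\delta_{k-1})$ with $0<\delta_1\le\dots\le\delta_{k-1}\le\frac12$. The complex $G$ is \emph{$(\bd,A)$-regular} if $d_S\ge\delta_{|S|}$ for $1\le|S|\le k-1$, and $G_S$ is $\delta_{|S|}^A$-regular for $2\le|S|\le k-1$.
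\end{definition}

Note that the error in a layer is never required to be small compared with the densities of lower layers.

\begin{definition}
A \emph{pattern} $F$ consists of a finite vertex set $V$, a type map $\tau:V\to[t]$, and a family of nonempty subsets of $V$ called \emph{faces}. We require that $\tau$ is injective on each face, and that nonempty subsets of faces are faces. Given \emph{weights} $\nu_S:\prod_{i\in S}Y_i\to[0,\infty)$ for $S\subseteq[t]$, we put
\[
\nu_F(x)=\prod_{e\text{ a face of }F}\nu_{\tau(e)}(x_e),\qquad x\in\prod_{v\in V}Y_{\tau(v)}.
\]
Averages are taken over uniformly random $x$ in this product. The \emph{weights of a complex} $G$ are $\nu_S=\1_{G_S}/d_S$ for $2\le|S|\le k-1$, and $\nu_S=1$ otherwise. We abbreviate $d_{\tau(e)}$ to $d_e$.
\end{definition}

So $\E\,\nu_F$ is the number of homomorphic copies of $F$ in $G$, divided by the number predicted by the densities.

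\subsection{Formal statements of the main theorems}

\begin{theorem}[Counting lemma]\label{thm:count}
For every $k\ge2$ there are $C,c>0$ such that the following holds for $m\ge k$ and $A\ge Cm^k$. Let $H$ be $\eps$-regular on a $(\bd,A)$-regular complex $G$, and put $\eta=C(\eps+\delta_{k-1}^A)^c$. Let $F$ be a pattern with at most $m$ vertices, and let $E$ be its set of faces of size $k$. Then:
\begin{enumerate}
\item[(a)] $|\E\,\nu_F-1|\le\delta_{k-1}^{cA}$.
\item[(b)] For every $e\in E$ and all functions $g_{e'}$ with values in $[-1,1]$,
\[
\Big|\E\,\nu_F(x)\,(\1_H(x_e)-d_e)\prod_{e'\in E\setminus\{e\}}g_{e'}(x_{e'})\Big|\le\eta.
\]
\item[(c)] $\big|\E\,\nu_F(x)\prod_{e\in E}\1_H(x_e)-\prod_{e\in E}d_e\big|\le m^k\eta$. The same holds if, for some of the faces $e$, we replace $\1_H(x_e)$ and $d_e$ by $1-\1_H(x_e)$ and $1-d_e$.
\end{enumerate}
\end{theorem}

If $F$ is the $k$-uniform octahedron and $g_{e'}=\1_H-d_{e'}$, then (b) says that $H$ is $\eta$-quasirandom in Gowers's sense. The converse implication is the standard Lemma \ref{lem:cs}(a) below.

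\begin{theorem}[Cylinder regularity lemma]\label{thm:cyl}
For $t\ge k\ge2$, $A\ge1$ and $0<\eps\le\frac12$ there are $\delta_1\le\dots\le\delta_{k-1}\le\eps$, with
\[
1/\delta_j\le\exp_{k-j}\big((At/\eps)^C\big),
\]
such that the following holds for every $t$-partite $k$-graph $H$. There is a partition of $X_{[t]}$ into at most $1/\delta_1$ cells such that all but an $\eps$-fraction of the tuples lie in cells $K(G)$ for which $G$ is $(\bd,A)$-regular and $H$ is $\eps$-regular on $G$.
\end{theorem}

Now let $H$ be an ordinary $k$-graph. A \emph{complex on $V(H)$} is a family $\Gamma$ of nonempty subsets of $V(H)$ of size less than $k$ that is closed under taking nonempty subsets. We apply Definition \ref{def:reg} to it by taking $X_1=\dots=X_t=V(H)$. A tuple belongs to $G_S$ (or $H_S$) if its entries are distinct and form a member of $\Gamma$ (or an edge of $H$). The resulting notions do not depend on $t\ge k$. We write $d(H\mid\Gamma)$ for the common value of $d_S$ with $|S|=k$.

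\begin{theorem}[Quasirandom subsets and R\"odl's theorem]\label{thm:subset}
For $k\ge3$, $A\ge1$ and $0<\eps\le\frac12$ there are $\delta_1\le\dots\le\delta_{k-1}\le\eps$ and $n_0$, with
\[
1/\delta_1,\ n_0\le\exp_{2k-2}\big((A/\eps)^C\big),
\]
such that every $k$-graph $H$ with at least $n_0$ vertices is $\eps$-regular on some $(\bd,A)$-regular complex $\Gamma$ on $V(H)$. If $H$ has no induced copy of a $k$-graph $H_0$, then we can also ensure that $d(H\mid\Gamma)\in[0,\eps]\cup[1-\eps,1]$, with $C$ depending on $H_0$.
\end{theorem}

\section{The counting lemma}\label{sec:count}
\subsection{Three applications of Cauchy--Schwarz}
In this subsection and the next, the weights $\nu_S$ are arbitrary. For $0\le\alpha\le1$, we call them \emph{$(m,\alpha)$-pseudorandom} if $|\E\,\nu_F-1|\le\alpha$ for every pattern $F$ with at most $m$ vertices. The functions $f,g,h,u_v$ below take values in $[-1,1]$.

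Let $F$ be a pattern on $V$. For $W\subseteq V$, the pattern $F-W$ is obtained by deleting $W$ and all faces meeting $W$. For $U\subseteq V$, the pattern $F^U$ is obtained by \emph{doubling} each $v\in U$ into two vertices $v^0,v^1$ of the same type. Each $\omega\in\{0,1\}^U$ selects a copy of $F$, and the faces of $F^U$ are the faces of these copies. We write $x^\omega$ for the restriction of $x$ to the copy selected by $\omega$. For a function $f$ of $x_V$, define
\[
\cut(f;F,U)=\max\Big|\E\,\nu_F\,f\prod_{v\in U}u_v\Big|,\qquad
\oct(f;F,U)=\Big|\E\,\nu_{F^U}(x)\prod_{\omega\in\{0,1\}^U}f(x^\omega)\Big|.
\]
The maximum is over all \emph{test functions} $u_v$, where $u_v$ may depend on every coordinate except $x_v$. If $U=\emptyset$, both quantities equal $|\E\,\nu_Ff|$.

Part (c) of the next lemma is a variant of the strong linear forms lemma of \cite{CFZ2}.

\begin{lemma}\label{lem:cs}
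Let $F$ be a pattern on $V$, and suppose that the weights are $(2|V|,\alpha)$-pseudorandom.
\begin{enumerate}
\item[(a)] $\cut(f;F,U)\le2\oct(f;F,U)^{1/2^{|U|}}$.
\item[(b)] If $g$ does not depend on $x_W$, then $|\E(\nu_F-\nu_{F-W})g|\le3\sqrt\alpha$.
\item[(c)] Let $v\notin W$, and obtain $F'$ from $F$ by deleting the faces that contain $v$ and meet $W$. If $g$ does not depend on $x_W$ and $h$ does not depend on $x_v$, then $|\E(\nu_F-\nu_{F'})gh|\le4\alpha^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We double the vertices of $U$ one at a time. Let $F_*$ be the current pattern when we reach $v$. The product of the current copies of $u_v$ does not depend on $x_v$. Apply Cauchy--Schwarz with respect to the weight $\nu_{F_*-\{v\}}$, whose mean is at most $2$. This removes that product and doubles $v$, and it bounds the square of the current average by twice the next one.

(b) Write $\nu_F=\nu_{F-W}N$. By Cauchy--Schwarz, the square of the left-hand side is at most $2\,\E\,\nu_{F-W}(\E_{x_W}N-1)^2$. Expanding the square gives three averages of patterns, with coefficients $1,-2,1$. So this is at most $8\alpha$.

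(c) Let $R=V\setminus(W\cup\{v\})$. Write $\nu_F=\nu_{F'}N$ and $\nu_{F'}=\mu_0(x_R)\mu_1(x_R,x_v)\mu_2(x_R,x_W)$. Here $\mu_0,\mu_1,\mu_2$ collect the faces of $F'$ that lie in $R$, contain $v$, and meet $W$, respectively. Apply Cauchy--Schwarz twice, first doubling $v$ to remove $h$, and then doubling the whole block $W$ to remove $g$. This gives
\[
|\E\,\nu_{F'}(N-1)gh|^4\le8\,\E\,\mu_0\prod_{i=0}^1\mu_1(x_R,x_v^i)\prod_{j=0}^1\mu_2(x_R,x_W^j)\prod_{i,j=0}^1\big(N(x_R,x_v^i,x_W^j)-1\big).
\]
Expand the last product into $16$ terms. Each face in the $(i,j)$ copy of $N$ contains $v^i$ and meets $W^j$, so different copies share no face. A nonempty subset of such a face belongs either to the same copy of $N$ or to one of the factors $\mu_0,\mu_1,\mu_2$. Hence each term is, up to sign, the average of a pattern on at most $2|V|$ vertices. The signs sum to zero, so the right-hand side is at most $128\alpha$.
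\end{proof}

\subsection{Removing auxiliary vertices}
The following is the main technical result of the paper.

\begin{theorem}\label{thm:main}
For every $n\ge0$ there are $C_n,c_n>0$ such that the following holds for every pattern $F$ on $V$ and every $U\subseteq V$ with $|U|=n$.
\begin{enumerate}
\item[(i)] Suppose that the weights are $(2^{n+1}|V|,\alpha)$-pseudorandom, that $W\subseteq V\setminus U$, and that $f$ does not depend on $x_W$. Then
\[
\cut(f;F,U)\le C_n\big(\cut(f;F-W,U)+\alpha\big)^{c_n}.
\]
\item[(ii)] Suppose that the weights are $(2^{n+2}|V|,\alpha)$-pseudorandom. Then for every $f$,
\[
\oct(f;F,U)\le C_n\big(\cut(f;F,U)+\alpha\big)^{c_n}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For $a,b\in[0,2]$, write $a\preceq b$ if $a\le C(b+\alpha)^c$ for some $C\ge1\ge c>0$ depending only on $n$. Since $\alpha\le1$, a chain of such inequalities whose length is bounded in terms of $n$ yields another one.

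We use induction on $n$. For $n=0$, (i) follows from Lemma \ref{lem:cs}(b), and (ii) is trivial. Let $n\ge1$.

We first prove (i). For $I\subseteq U$, obtain $F_I$ from $F$ by deleting all faces that meet both $I$ and $W$. This is again a pattern. We claim that if $v\in U\setminus I$ and $J=I\cup\{v\}$, then
\begin{equation}\label{eq:detach}
\cut(f;F_I,U)\preceq\cut(f;F_J,U).
\end{equation}
Take test functions attaining the left-hand side, and put $g=fu_v$ and $U'=U\setminus\{v\}$. The remaining test functions are admissible for $U'$, so Lemma \ref{lem:cs}(a) gives
\[
\cut(f;F_I,U)\le\cut(g;F_I,U')\preceq\oct(g;F_I,U').
\]
The function averaged in the last expression is $\prod_\omega f(x^\omega)\cdot\prod_\omega u_v(x^\omega)$. The first product does not depend on $x_W$, and the second does not depend on $x_v$. Moreover, $(F_J)^{U'}$ is obtained from $(F_I)^{U'}$ by deleting the faces that contain $v$ and meet $W$. These patterns have at most $2|V|$ vertices, so Lemma \ref{lem:cs}(c) gives
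\[
\oct(g;F_I,U')\le\oct(g;F_J,U')+4\alpha^{1/4}.
\]
Finally, by (ii) for $n-1$, and since $u_v$ is an admissible test function for $v$,
\[
\oct(g;F_J,U')\preceq\cut(g;F_J,U')\le\cut(f;F_J,U).
\]
This proves \eqref{eq:detach}. Applying it $n$ times, we get $\cut(f;F,U)\preceq\cut(f;F_U,U)$.

Let $R=V\setminus(U\cup W)$. No face of $F_U$ meets both $U$ and $W$, so $\nu_{F_U}=\mu(x_R,x_W)\mu'(x_R,x_U)$ with $\mu,\mu'\ge0$. The test functions can be chosen separately for each value of $(x_R,x_W)$, and it is optimal to maximize $\E_{x_U}\,\mu'f\prod_vu_v$ for each such value. This maximization problem does not involve $x_W$. So $\cut(f;F_U,U)$ is attained by test functions that do not depend on $x_W$. As $F_U-W=F-W$, Lemma \ref{lem:cs}(b) now gives
\[
\cut(f;F_U,U)\le\cut(f;F-W,U)+3\sqrt\alpha,
\]
which completes the proof of (i).

For (ii), let $U^0$ and $U^1$ be the two copies of $U$ in $F^U$. Each factor $f(x^\omega)$ with $\omega\ne0$ omits a coordinate $v^0\in U^0$, and so it can be absorbed into the test function for $v^0$. The factor $f(x^0)$ does not depend on $x_{U^1}$. Applying (i) to $F^U$ with $W=U^1$, and noting that $F^U-U^1$ is a copy of $F$, we obtain
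\[
\oct(f;F,U)\le\cut\big(f(x^0);F^U,U^0\big)\preceq\cut(f;F,U).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}
We use induction on $k$. For $k=2$ all weights equal $1$, so (a) is trivial. For $k\ge3$, the top layer of $G$ is a $(k-1)$-graph that is $\delta_{k-1}^A$-regular on the complex formed by the lower layers. Apply (c) in uniformity $k-1$, and divide by the product of the densities of the faces of size $k-1$. Since $\delta_{k-2}\le\delta_{k-1}\le\frac12$, we get
\[
|\E\,\nu_F-1|\le\delta_{k-1}^{-m^{k-1}}\cdot Cm^{k-1}(2\delta_{k-1}^A)^c\le\delta_{k-1}^{cA/2},
\]
provided that $A/m^k$ is large enough in terms of $k$. This proves (a).

By (a) with $2^{k+1}m$ in place of $m$, the weights of $G$ are $(2^{k+1}m,\alpha)$-pseudorandom for $\alpha=\delta_{k-1}^{cA}$. Put $f=\1_H(x_e)-d_e$ and $W=V\setminus e$. Every $e'\in E\setminus\{e\}$ omits a vertex of $e$, so the left-hand side of (b) is at most $\cut(f;F,e)$. By Theorem \ref{thm:main}(i), this is at most $C(\cut(f;F-W,e)+\alpha)^c$.

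Now $\nu_{F-W}$ is a multiple of the indicator function of $K_{\tau(e)}(G)$, and has mean at most $2$. The maximum defining $\cut(f;F-W,e)$ is attained by $\pm1$-valued test functions, which divide $K_{\tau(e)}(G)$ into $2^k$ test sets. Hence $\cut(f;F-W,e)\le2^{k+1}\eps$, and (b) follows.

For (c), replace the factors $\1_H(x_e)$ by $d_e$ one at a time using (b), and then apply (a). Complemented factors are handled in the same way. \qed

\section{Cylinder regularity}\label{sec:cyl}
In this section we prove Theorem \ref{thm:cyl}. Increasing $A$ only strengthens the regularity requirement, so we may assume that $A\ge Ct^k$ for a large constant $C$. Put $\beta_k=\eps/4$ and $M_k=t^k/\beta_k^2$, and for $j=k-1,\dots,1$ put
\[
\delta_j=\tfrac12e^{-k^2M_{j+1}/\eps},\qquad\beta_j=\delta_j^A/4,\qquad M_j=3kt^kM_{j+1}/\beta_j^2.
\]
These $\delta_j$ satisfy the bounds in the theorem.

\subsection{The splitting process}
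Let $G$ be a complex with nonempty cell. For $|S|=j\in[k]$, define
\[
R_j=\{x\in X_{[t]}:x_T\in G_T\text{ whenever }1\le|T|<j\},\quad R_S=\{x\in R_j:x_S\in G_S\},\quad\rho_S=\frac{|R_S|}{|R_j|}.
\]
Thus $R_1=X_{[t]}$ and $R_k=K(G)$. A \emph{witness of level $j\ge2$} is a test set $Q$ for some $S$ of size $j$ such that
\begin{equation}\label{eq:witness}
\big|\E_{x\in R_j}(\1_{G_S}(x_S)-\rho_S)\1_Q(x_S)\big|>\beta_j.
\end{equation}
Given a witness, we \emph{split} $G$ into $2^j$ children. For each $i\in S$, replace $G_{S\setminus\{i\}}$ by either $Q_i$ or $G_{S\setminus\{i\}}\setminus Q_i$. Then delete from the higher layers all tuples that are no longer supported. The cells of the children partition $K(G)$.

Start from the complete complex, and keep splitting any complex that has a nonempty cell and a witness. By \eqref{eq:witness}, $\1_Q$ is not constant on $R_j$, so $R_j$ shrinks strictly in every child. The process therefore ends, and produces a finite tree. A uniformly random $x\in X_{[t]}$ determines a path from the root to a leaf. Let $N_j$ be the expected number of splits of level $j$ on this path.

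\begin{lemma}\label{lem:potential}
For $2\le j\le k$ we have $N_j+\dots+N_k\le M_j$. For $1\le j\le k-1$, the random leaf $G$ satisfies $\E\ln(|R_j|/|K(G)|)\le kM_{j+1}$.
\end{lemma}

\begin{proof}
For $|S|=k$, the number $\rho_S$ is the density of $H_S$ in the current cell, so it is a martingale along the path. At a split of level $k$, \eqref{eq:witness} shows that one of these martingales has conditional variance at least $\beta_k^2$. Since $\sum_{|S|=k}\rho_S^2\le t^k$, we get $N_k\le M_k$.

Now let $j\le k-1$, and let $R$ be either $R_j$ or one of the sets $R_S$ with $|S|=j$. As $K(G)\subseteq R$, the quantity
\[
\Phi(R)=\ln\big(|R|/|K(G)|\big)
\]
is nonnegative, and it is zero at the root. Consider one split, and let $p(\sigma)$ be the fraction of $K(G)$ that goes to the child $\sigma$.

If the split has level greater than $j$, then $R$ can only shrink. So the expected increase of $\Phi(R)$ is at most $\sum_\sigma p(\sigma)\ln(1/p(\sigma))\le k$.

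If it has level at most $j$, then $R$ is also partitioned among the children, say in proportions $q_R(\sigma)$. So the expected decrease of $\Phi(R)$ is exactly
\[
D(p\,\|\,q_R)=\sum_\sigma p(\sigma)\ln\frac{p(\sigma)}{q_R(\sigma)}\ge0.
\]

Suppose that the split comes from a witness for $S$ with $|S|=j$. By \eqref{eq:witness}, the distributions $q_{R_j}$ and $q_{R_S}$ differ by more than $\beta_j$ on the child corresponding to $Q$. Whatever $p$ is, Pinsker's inequality and the triangle inequality give
\[
D(p\,\|\,q_{R_j})+D(p\,\|\,q_{R_S})\ge\beta_j^2.
\]
There are at most $2t^k$ choices of $R$. Summing the changes of $\sum_R\Phi(R)$ along the path, we obtain $\beta_j^2N_j\le2kt^k(N_{j+1}+\dots+N_k)$ for $2\le j\le k-1$. The first claim follows by downward induction. Summing the changes of $\Phi(R_j)$ alone gives the second.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cyl}}
Cut the tree off at depth $\lfloor kM_2/\eps\rfloor$. This gives a partition into at most $2^{k^2M_2/\eps}\le1/\delta_1$ cells. By Lemma \ref{lem:potential} and $k$ applications of Markov's inequality, all but an $\eps$-fraction of the tuples lie in the cell of a complex $G$ that has no witness and satisfies
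\[
\rho_S\ge|K(G)|/|R_j|\ge2\delta_j\qquad\text{whenever }1\le|S|=j\le k-1.
\]
We show by induction on $j$ that the $j$th layer of such a $G$ has the required properties. For $j=1$ we have $d_S=\rho_S\ge\delta_1$.

Let $|S|=j\ge2$, and let $F$ be the pattern on $[t]$ whose faces are all nonempty sets of size less than $j$. The weights $\nu_F$ and $\nu_{F-([t]\setminus S)}$ are multiples of the indicator functions of $R_j$ and $K_S(G)$. By Theorem \ref{thm:count}(a), the weights of the first $j-1$ layers are $(2t,\delta_{j-1}^2)$-pseudorandom. So by Lemma \ref{lem:cs}(b), if $x$ is uniform on $R_j$, then the law of $x_S$ is within total variation distance $5\delta_{j-1}\le\beta_j$ of the uniform distribution on $K_S(G)$.

Hence $|d_S-\rho_S|\le\beta_j$, and the absence of witnesses implies that $G_S$ is $4\beta_j$-regular. For $j<k$ this gives $d_S\ge\delta_j$ and $\delta_j^A$-regularity. For $j=k$ it says that $H$ is $\eps$-regular on $G$. \qed

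\section{Proof of Theorem \ref{thm:subset}}\label{sec:subset}
We follow the scheme of \cite{CF,GSW}: find one regular complex, apply Ramsey's theorem, and equalize the densities at random.

Let $C_1$ be a large constant, and put $\zeta=\eps^{C_1}$, $s=\lceil1/\zeta\rceil$ and $B=C_1A$. By the Erd\H os--Rado bound \cite{ER}, there is $t\le\exp_{k-1}(\eps^{-C})$ such that every $s$-coloring of the $k$-subsets of $[t]$ has a monochromatic set of size $s$. Let $n=|V(H)|$, and choose $t$ disjoint sets of $\lfloor n/t\rfloor$ vertices. Theorem \ref{thm:cyl} gives a $((\gamma_1,\dots,\gamma_{k-1}),B)$-regular complex $G$ on which $H$ is $\zeta$-regular, where $\gamma_{k-1}\le\zeta$ and $1/\gamma_1\le\exp_{2k-2}((A/\eps)^C)$. After relabeling, there is a number $d\in[0,1]$ with $|d_S-d|\le\zeta$ for all $k$-sets $S\subseteq[s]$.

Put $\ell=\gamma_1\lfloor n/t\rfloor$. Mark subsets of $Y_1\cup\dots\cup Y_s$ independently, as follows. A vertex of $Y_i$ is marked with probability $\ell/|Y_i|$. A set $T$ with $2\le|T|\le k-1$ is marked with probability $\gamma_{|T|}\nu(T)$. Here $\nu(T)$ is its weight in $G$ if its vertices lie in distinct parts, and $\nu(T)=1$ otherwise. Let $\Gamma$ consist of the sets all of whose nonempty subsets are marked, and let $Z$ be its vertex set. Give $\Gamma$ the weights $\tilde\nu_S=\1_\Gamma/\gamma_{|S|}$ for $2\le|S|\le k-1$, and $\tilde\nu_S=1$ otherwise.

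Let $F$ be a pattern on a set $V$ of $m\le2k$ vertices, and fix $\varphi:V(H)^V\to[-1,1]$. For $\pi:V\to[s]$, let $F_\pi$ be the pattern with type map $\pi$ whose faces are the faces of $F$ on which $\pi$ is injective. We claim that, with high probability,
\begin{equation}\label{eq:sym}
\E_{x\in Z^V}\,\tilde\nu_F\,\varphi=\E_\pi\,\E\,\nu_{F_\pi}\varphi\pm\gamma_1^B.
\end{equation}
Indeed, $|Z|$ is concentrated around $s\ell$, all weights involved are at most $\gamma_1^{-C}$, and only an $O(1/\ell)$-fraction of the tuples on either side have repeated entries. The sum of $\tilde\nu_F\varphi$ over injective $x\in Z^V$ has expectation
\[
(s\ell)^m\big(\E_\pi\,\E\,\nu_{F_\pi}\varphi+O(\gamma_1^{-C}/\ell)\big).
\]
Disjoint tuples contribute independently, so its variance is $O(\gamma_1^{-C}(s\ell)^{2m-1})$. By Chebyshev's inequality, if $n\ge n_0=t\gamma_1^{-CB}$, then some outcome satisfies $|Z|\ge s\ell/2$ and satisfies \eqref{eq:sym} for the boundedly many pairs $(F,\varphi)$ used below.

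Taking $\varphi=1$ and using Theorem \ref{thm:count}(a), we get $|\E\,\tilde\nu_F-1|\le2\gamma_j^{cB}$ whenever all faces of $F$ have size at most $j\le k-1$. For a set $S$ of size $j$, let $\partial S$ be the pattern of its nonempty proper subsets. Let $2\le j\le k-1$. Expanding the product defining $\oct(\1_\Gamma-\gamma_j;\partial S,S)$, with the weights $\tilde\nu$, gives a signed sum of such averages whose main terms cancel. So this quantity is at most $C\gamma_j^{cB}$. By Lemma \ref{lem:cs}(a), if $C_1$ is large, the $j$th layer of $\Gamma$ has density at least $\delta_j=\gamma_j/2$ and is $\delta_j^A$-regular. We take $\delta_1=\gamma_1/(2t)$.

For $|S|=k$, apply \eqref{eq:sym} with $F=(\partial S)^S$ and $\varphi=\prod_\omega(\1_H(x^\omega)-d)$. If $\pi$ is injective, its term is at most $C\zeta^c$ in absolute value, by Theorem \ref{thm:count}(b) and the choice of $d$. The other maps $\pi$ have total probability at most $2k^2/s$, and their terms are at most $2$ in absolute value. So $\oct(\1_H-d;\partial S,S)\le C\zeta^c$. By Lemma \ref{lem:cs}(a), $H$ is $\eps$-regular on $\Gamma$ if $C_1$ is large.

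Finally, let $H_0$ have $h\ge k$ vertices. Apply what we have proved with $\max(A,Ch^k)$ in place of $A$ and $\eps^{C'}$ in place of $\eps$, where $C'$ is large in terms of $h$. Suppose that $\eps<d(H\mid\Gamma)<1-\eps$. Use Theorem \ref{thm:count}(c) on $h$ copies of $V(H)$, with the complete pattern on $V(H_0)$, complementing the factors at the non-edges of $H_0$. The main term is at least $\eps^{h^k}$, which exceeds the error. So some tuple contributes to the count. Its entries are distinct, since all its pairs belong to $\Gamma$, and hence it is an induced copy of $H_0$. This is a contradiction. \qed

\section{Proofs of the lower bounds}\label{sec:lower}
In this section $k=t=3$, the vertex classes are $X,Y,Z$, and $\eps$ is sufficiently small. We write $\mu$ for the uniform probability measure on a vertex class.

\subsection{A double-exponential bound}
\begin{proposition}\label{prop:double}
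There are absolute constants $A,c>0$ such that, for some tripartite $3$-graph $H$ depending on $\eps$, the following holds whenever $\delta_1\le\delta_2\le\eps$. Suppose that $X\times Y\times Z$ is partitioned into $N$ cells, and that all but an $\eps$-fraction of the triples lie in cells of $(\bd,A)$-regular complexes on which $H$ is $\eps$-regular. Then $N\ge2^{2^{\eps^{-c}}}$.
\end{proposition}

\begin{proof}
Let $b$ be a power of two with $\frac12\eps^{-1/11}<b\le\eps^{-1/11}$. Put $q=2^b$, $D=q^2/b$, $n=b^2/4$ and $\Omega=[n]\times[D]$. Let $X=Z=[q]^\Omega$ and $Y=[q]^\Omega\times[q]^\Omega$. For $y=(y',y'')$ and $i\in[n]$, put
\[
s_i(x,y)=|\{l:x_{il}=y'_{il}=1\}|,\qquad s_i'(y,z)=|\{l:y''_{il}=z_{il}=1\}|.
\]
Let $xyz$ be an edge if $s_is_i'>0$ for some $i$. The variables $s_i,s_i'$ are independent, with mean $1/b$ and second moment at most $1$. In particular, $H$ has density at most $1/4$.

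We need the following variant of the disjointness bound of Babai, Frankl and Simon \cite{BFS}. Let $I\subseteq[n]$ be nonempty, and put $\lambda=|I|/b$. If a random $(x,y)\in X'\times Y''$ has $s_i=0$ for all $i\in I$ with probability at least $e^{-\lambda/6}$, then
\begin{equation}\label{eq:disj}
\min\{\mu(X'),\mu(Y'')\}\le2e^{-\lambda q/24}.
\end{equation}
To see this, take $m=q/2$ independent random elements of $Y''$, and let $J$ be the set of positions in $I\times[D]$ where at least one of them has $y'_{il}=1$. There are $\lambda q^2$ positions. Had we sampled from $Y$, each would lie in $J$ independently with probability at least $1/3$. So by Chernoff's bound, $|J|<\lambda q^2/6$ has probability at most $\mu(Y'')^{-m}e^{-\lambda q^2/24}$. Now consider the probability that a uniform $x\in X$ has no entry $1$ in $J$. Bounding it below by Jensen's inequality, we get
\[
\mu(X')e^{-\lambda m/6}\le e^{-\lambda m/3}+\mu(Y'')^{-m}e^{-\lambda qm/12}.
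\]
If $\mu(Y'')\ge e^{-\lambda q/24}$, the right-hand side is at most $2e^{-\lambda m/3}$. This proves \eqref{eq:disj}.

By Markov's inequality, some cell satisfying the regularity conditions has measure at least $1/(10N)$, has $H$-density at most $1/2$, and gives $\sum_i(s_i^2+s_i'^2)$ average at most $20n$. Let its vertex sets be $X',Y',Z'$. Let its graphs be $P\subseteq X'\times Y'$, $P'\subseteq Y'\times Z'$ and $R\subseteq X'\times Z'$, with densities $p,p',r$. Call $y\in Y'$ \emph{typical} if its degrees in $P$ and $P'$ are at least half the average. All but an $\eps$-fraction of $Y'$ is typical. For typical $y$, let $a_i(y)$ be the fraction of its $P$-neighbors $x$ with $s_i(x,y)>0$, and define $a_i'(y)$ similarly.

The triangles with $s_i,s_i'>0$ form a test set consisting entirely of edges. So they make up at most a $2\eps$-fraction of the cell, which has size at most $2pp'r|X'||Y'||Z'|$. Counting them through each $y$, using the regularity of $R$, gives
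\[
\E_{y\in Y'}\,\1_{y\text{ typical}}\,a_i(y)a_i'(y)\le20\eps.
\]
Put $\theta=\sqrt{80n\eps}=O(b^{-9/2})$. Then at least half of the $y\in Y'$ are typical and have $\min(a_i(y),a_i'(y))\le\theta$ for all $i$. By symmetry, we may assume that there is a set $Y^*$ of at least $|Y'|/4$ typical vertices, each having $a_i(y)\le\theta$ for at least $n/2$ indices $i$.

Suppose first that $p\ge e^{-b/100}$. There are $I\subseteq[n]$ of size $n/2$ and $Y''\subseteq Y^*$ of size at least $2^{-n}|Y^*|$ such that $a_i(y)\le\theta$ for all $i\in I$ and $y\in Y''$. On $X'\times Y''$, all the $s_i$ with $i\in I$ vanish with probability at least $\frac p2(1-n\theta)\ge e^{-b/48}$. So \eqref{eq:disj} applies with $\lambda=b/8$.

Suppose instead that $p<e^{-b/100}$, so that also $\delta_2<e^{-b/100}$. Choose $i$ such that $Y''=\{y\in Y^*:a_i(y)\le\theta\}$ has size at least $|Y'|/8$. By Lemma \ref{lem:cs}(b), the marginal of the cell on $P$ is within $5\delta_2^{cA}$ of uniform. Since $s_i\le D\le4^b$ and $A$ is large, $\E_Ps_i^2\le21n$. Cauchy--Schwarz gives
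\[
\E_P\,\1_{Y''}s_i\le\sqrt{21n\theta}=o(1/b).
\]
The function $\1_{Y''}s_i$ is a sum of $D$ indicators of rectangles. So its averages over $P$ and over $X'\times Y'$ differ by at most $D\delta_2^{A-1}=o(1/b)$. Hence $s_i$ vanishes on $X'\times Y''$ with probability $1-o(1/b)$, and \eqref{eq:disj} applies with $\lambda=1/b$.

In both cases $1/(10N)\le\mu(X')\mu(Y')\le2^{n+4}e^{-2^b/(24b)}$, which proves the proposition.
\end{proof}

\subsection{A tower-type bound for product partitions}
A \emph{product partition of order $L$} divides $X\times Y\times Z$ into at most $L$ boxes $X'\times Y'\times Z'$. In each box, it divides each of $X'\times Y'$, $Y'\times Z'$ and $X'\times Z'$ into at most $L$ graphs. Every choice of one graph from each of the three is a complex. These are the cylinder chain partitions of \cite{GSW}.

Call such a complex \emph{good} if $H$ is $\eps$-regular on it and each of its graphs is $\eps\delta$-regular, where $\delta$ is the product of their densities. Suppose that $\psi(x)\le\eta x^{40}$. By the graph counting lemma and Lemma \ref{lem:cs}(a), a chain that is $(\eta,\psi)$-quasirandom in the sense of \cite{GSW} is then good with $\eps=O(\eta^{1/8})$.

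\begin{proposition}\label{prop:tower}
There is a tripartite $3$-graph $H$ such that every product partition in which all but an $\eps$-fraction of the triples lie in good complexes has order at least $\twr(\eps^{-c})$.
\end{proposition}

\begin{proof}
For a bipartite graph with sides $V,W$, partitioned into sets $V_i$ and $W_j$, define the \emph{irregularity} to be
\[
\frac1{|V||W|}\sum_{i,j}\ \min_{d\in[0,1]}\ \max_{V'\subseteq V_i,\,W'\subseteq W_j}\big|e(V',W')-d|V'||W'|\big|.
\]
We use Gowers's lower bound \cite{G97}, in the form given by Fox and Lov\'asz \cite{FL}. For $L=\twr(\eps^{-c})$ and arbitrarily large $m$, there is a graph $B\subseteq[m]\times[m]$ such that all partitions of its sides into at most $L$ parts have irregularity greater than $20\eps$.

Fix such a $B$ with $m$ large in terms of $L$, and let $|X|=|Y|=|Z|=n\to\infty$. Choose labels $a(x,y),a'(y,z)\in[m]$ uniformly and independently, and let $xyz$ be an edge if $(a(x,y),a'(y,z))\in B$. By Chernoff's bound and a union bound over rectangles, we may assume the following. For all $X',Z'$ of size at least $\eps n/L$, and for all but $o(n)$ vertices $y$, every label appears on a $(1+o(1))/m$ fraction of $X'$ and of $Z'$. The link $H_y$ on $X'\times Z'$ is then an almost balanced blow-up of $B$.

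Suppose that there is a partition as in the statement with order $L$. Some box $X'\times Y'\times Z'$ has measure at least $\eps/L$, and has at most a $2\eps$-fraction of its triples in complexes that are not good. We work in this box. Let its graphs be $P_i\subseteq X'\times Y'$, $P_j'\subseteq Y'\times Z'$ and $R_l\subseteq X'\times Z'$, with densities $p_i,p_j',r_l$. Let $w_{ijl}$ be the measure of the corresponding cell and $d_{ijl}$ its $H$-density. Put $d_{ij}=\sum_ld_{ijl}r_l$, summing over those $l$ for which $(i,j,l)$ is good.

Let $Q\subseteq P_i$ and $Q'\subseteq P_j'$. Insert $1=\sum_l\1_{R_l}(x,z)$ into the average of $\1_H\1_Q\1_{Q'}$. For each good $(i,j,l)$, use the regularity of $H$ and then that of $R_l$. This gives
\[
\big|\E(\1_H-d_{ij})\1_Q\1_{Q'}\big|\le\sum_{l\text{ good}}\eps(w_{ijl}+p_ip_j'r_l)+\sum_{l\text{ not good}}w_{ijl}.
\]
The right-hand sides sum over $i,j$ to at most $4\eps$. The neighborhoods in $Q$ and $Q'$ can be chosen separately for each $y$. Treating the two signs separately, we find that the partitions of $H_y$ by the neighborhoods $P_i(y)$ and $P_j'(y)$ have average irregularity at most $8\eps$. So an almost balanced blow-up of $B$ has partitions into at most $L$ parts with irregularity at most $9\eps$.

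It remains to transfer these partitions to $B$. By the Frieze--Kannan lemma \cite{FK}, $B$ is within $\eps/L^2$ in cut norm of a step function with $O_{L,\eps}(1)$ steps on each side. Divide each step in the same proportions as its blow-up is divided, up to rounding. The irregularity of the step function depends only on these proportions. Passing to the step function costs at most $2\eps$ in the blow-up and at most $\eps$ in $B$. As $m$ and $n$ are large, we obtain partitions of $B$ with irregularity at most $13\eps$, a contradiction.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:concl}
As for graphs, Theorem \ref{thm:cyl} does not replace the full regularity lemma in every application. In particular, it gives no new bound for the removal lemma, whose proof needs one partition that serves all copies of a hypergraph at once.

We have shown that the height of the tower in Theorem \ref{thm:cyl} is optimal only for $k=3$. We expect that every layer really does cost an exponential.

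\begin{conjecture}
For every $k\ge4$ and all sufficiently large $A$, the partition in Theorem \ref{thm:cyl} may require $\exp_{k-1}(\eps^{-c})$ cells.
\end{conjecture}

Half of the height $2k-2$ in Theorem \ref{thm:subset} comes from Ramsey's theorem, and we do not know whether this part is needed. Finally, our exponent $c$ in Theorem \ref{thm:count} decays rapidly with $k$, whereas over a complete complex the error is linear in $\eps$.

\begin{question}
Does Theorem \ref{thm:count} hold with $\eta=C(\eps+\delta_{k-1}^{cA})$?
\end{question}

\end{document}
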